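# Embeddability in 3-Space and Normal Surfaces with Unknown Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two basic questions about a simplicial complex are what surfaces it contains and whether it lies in ℝ³. The second is decidable and NP-hard, but the published algorithm has a running time bound beyond a tower of exponentials. Even for recognizing link exteriors, the best published bound is doubly exponential. We show that embeddability of a complex with n simplices can be decided in time 2^{O(n log n)}.

The main tool is an algorithm for finding normal surfaces of given genus when neither the boundary curves nor their number is specified. Genus is then not a linear function of the normal coordinates. We show that it is nevertheless certified by a finite automaton whose states have almost linear size. We also use this to bound the genus of a knot over all Dehn surgeries on a link in its complement.

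## 1. Introduction

The genus of a knot in a closed orientable 3-manifold Y is the least genus of an embedded orientable surface that it bounds. Agol, Hass and Thurston showed that bounding it from above is NP-complete [AHT]. Dunfield and Hirani argued that such spanning problems should be easier in ℝ³, or whenever b₂(Y) = 0, and proved this for a discrete least area problem [DH]. The linear programming method they use applies to 2-chains in any complex that embeds in ℝ³.

In that work the ambient space is given. Here we study problems in which it has to be found, beginning with the most basic one.

**1.1 Embeddability.** *Given a simplicial complex with n simplices, does it have a piecewise linear embedding in ℝ³?*

Matoušek, Sedgwick, Tancer and Wagner proved that this is decidable, with a running time bound larger than an iterated exponential [MSTW]. De Mesmay, Rieck, Sedgwick and Tancer proved that it is NP-hard [dMRST]. For a 3-manifold with t tetrahedra whose boundary consists of k tori, de Mesmay and Tancer recently obtained the bound 2^{t·2^{O(k)}} [dMT]. We show:

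**1.2 Theorem.** *Embeddability can be decided deterministically in time 2^{O(n log n)}. It is also in PSPACE.*

Up to the constant in the exponent, this is the worst-case cost of merely listing the cyclic orders of the triangles around the edges. The same method handles a version of the knot genus problem with infinitely many ambient manifolds.

**1.3 Surgery Genus.** *We are given an integer g, a triangulated orientable link exterior with n tetrahedra, and the meridian μ of one component as a simple loop of boundary edges. Is there a Dehn surgery on the other components after which that component has genus at most g?*

**1.4 Theorem.** *Surgery Genus can be decided in time 2^{O((n+g) log(n+g))}.*

Both problems ask for a surface of small genus with arbitrarily many boundary curves. The Euler characteristic of a normal surface is linear in its coordinates, but the number of boundary curves is not. On a torus, for instance, it is a greatest common divisor. One can count the curves by splitting a train track, which generalizes Euclid's algorithm. The difficulty is that the matching equations must be carried along, and their coefficients appear to grow without bound.

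Our main point is that, for a suitably chosen surface of bounded genus, these equations have a short description at every stage. Section 2 reduces both theorems to a problem about tracks. Sections 3 and 4 decompose a track into two trees and remove their long spirals. Section 5 gives the short description, and Section 6 builds the automaton.

## 2. Spines and tracks

All 3-manifolds are compact and oriented. One is *embeddable* if each of its components embeds in S³.

A *spine* is a 2-complex K, made from n triangles by identifying sides and having connected vertex links, together with a 3-manifold M that is its regular neighborhood. The surface Σ = ∂M is triangulated by two copies of each triangle of K. The gluing of these 2n triangles determines the spine, so there are 2^{O(n log n)} spines on a given set of triangles.

A *normal arc* in a triangle joins two different sides, and so cuts off one *angle*. A *pattern* x is a system of disjoint normal arcs that match along the edges of K. It is determined by the number of arcs at each angle, and its *weight* on an edge is the number of its points there. The pattern is a graph τ, and it thickens to a properly embedded surface P ⊂ M whose boundary γ is a normal multicurve in Σ.

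A *track* is a connected pattern. A track is *two-sided*, or has *genus h*, if P has this property. Capping off γ gives a closed surface P̂ in which τ is cellularly embedded. Its faces correspond to the curves of γ. A *handle curve* is a curve of γ whose two sides lie in the same component of Σ − γ.

Each triangle of Σ has one central region of Σ − γ. The other regions join up into strips, and a strip that starts at a side of a central region ends at another such side. Reglue the 2n triangles according to these strips. We call the resulting gluing data the *crushing* K_x.

**2.1 Track Problem.** *We are given a spine K with n triangles, a gluing K′ of the same triangles, an integer h, and sets E₀, E₁ of edges of K. Is there a two-sided track x of genus h with K_x = K′ that has weight 0 on each edge of E₀ and weight 1 on each edge of E₁? One may also require x to have a handle curve.*

**2.2 Theorem.** *Put N = n + h. The Track Problem can be decided in time 2^{O(N log N)}. It can also be decided in space polynomial in N.*

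We prove this in Sections 3–6. The rest of this section derives the applications.

Let x be a planar track. Attach 2-handles to M along γ, cut along the sphere P̂, and cap its two copies with balls. Call the result M′. Let ν(K) be the number of vertices of K minus twice the number of components. Put σ = 0 if P separates its component of M, and σ = 2 otherwise.

**2.3 Lemma.** *The crushing K_x is a spine of a manifold M_x, and ν(K_x) ≥ ν(K) + σ. The manifold M′ is embeddable if and only if equality holds and M_x is embeddable. If x is not a vertex link, then K_x has more vertices than K.*

*Proof.* Cut K along τ and cone off both copies of τ. This gives a complex with regular neighborhood M′, connected vertex links, and ν equal to ν(K) + σ. It consists of n triangles and some bigons. We remove the bigons one at a time. Any component that is reduced to a single edge is discarded. This loses a ball and does not change ν. There are three cases.

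(a) The sides of the bigon are different edges. Flatten it to an edge. Neither ν nor the regular neighborhood changes.

(b) Both sides run along one edge in the same direction. The bigon then gives an embedded sphere, after its poles are separated if they coincide. Cut along this sphere, cap with balls, and collapse each ball to an edge. There are two more vertices, so ν is unchanged if the sphere separates and increases by 2 otherwise.

(c) The sides run along one edge in opposite directions, giving a projective plane. Replace its regular neighborhood by a ball, and collapse the ball to an edge. There is one more vertex, so ν increases by 1.

In every case the links stay connected, and the effect on the boundary surface is to collapse the two copies of the bigon. So we end with K_x. Equality holds exactly when (c) never occurs and every sphere in (b) separates. This is automatic when M′ is embeddable. When equality holds, each component of M′ is a connected sum of components of M_x and balls. This proves the second assertion.

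If x is not a vertex link, then every vertex of K has an angle with no arcs, and that angle stays at its vertex. An angle with arcs moves to a cone point. Since (a)–(c) never merge vertices, the number of vertices increases. ∎

Call a planar track *simplifying* if K_x has more vertices than K, and either

- ν(K_x) = ν(K), or
- ν(K_x) = ν(K) + 2 and x has a handle curve.

**2.4 Proposition.** *If x is simplifying and M_x is embeddable, then M is embeddable. Conversely, if M is embeddable and Σ is not a union of spheres, then there is a simplifying track x with M_x embeddable.*

*Proof.* If ν(K_x) = ν(K), Lemma 2.3 shows that P separates and M′ is embeddable. Then M lies in the manifold obtained by taking the connected sum of two components of M′.

If x has a handle curve ε, then P does not separate, so again M′ is embeddable. Attach 2-handles to M along γ − ε. The result is M′ with a 1-handle whose feet lie on one boundary component, and this is embeddable.

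For the converse, we may assume that M ⊂ S³ is connected. Then π₁(K) is infinite. Call a surface transverse to K *normal* if it meets the triangles in normal arcs and circles. A returning arc can always be removed by an isotopy that lowers the weight on one edge by two and changes no other weight.

*Step 1: it suffices to find a suitable sphere or disc.* Let S be a normal sphere, or a normal disc with boundary outside M. Suppose that some track of S ∩ K is not a vertex link, and let x be an innermost one. All curves of γ except one, say ε, bound discs in S that contain only vertex links and circles. The interiors of these discs meet Σ only in inessential curves. By Dehn's lemma, the curves of γ − ε bound disjoint discs outside M.

So the manifold M° obtained by attaching 2-handles along γ − ε lies in S³. The manifold M′ is M° cut along a disc, and hence is embeddable. If that disc does not separate, its two copies lie in one component of ∂M′, as otherwise M° would contain a closed nonseparating surface. Then ε is a handle curve. By Lemma 2.3, x is as required.

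Suppose from now on that there is no such S.

*Step 2: a trivial edge.* Assume in this step that K has one vertex v. Among embeddings of M with v at the north pole of S³, choose one in which the 1-skeleton K¹ has least width in the sense of thin position. We claim that no edge has an interior local maximum.

If one did, some minimum would be followed directly by a maximum. The thin position argument of Gabai and Thompson [Ga, §4; Th] gives a level sphere S between them with no returning arcs. Thus S meets K in copies of the link of v and in circles. Let λ be the copy farthest from v, and delete from K the cone that λ bounds. The remaining parts of the edges all lie on one side of S.

Each remaining circle bounds a disc in S − λ, since λ is connected. Innermost disc surgeries therefore move the remaining parts of the triangles to that side too. Cone λ to the pole on the other side, and turn the picture over if necessary. This is an embedding of the same spine with smaller width, a contradiction.

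So K¹ is an unknotted bouquet. Choose a meridian circle for each edge. The exterior of K¹ contains a disc Δ whose boundary crosses these meridians exactly once in total. Choose Δ to meet the triangles minimally. There are then no circles of intersection.

If there were an arc of intersection, some outermost arc in a triangle would cut off a piece with at most one of that triangle's three meridian crossings. Surgery along this piece gives two discs, one of which again has exactly one crossing. This contradicts minimality, so Δ is disjoint from K. Let e be the edge whose meridian it crosses.

*Step 3: π₁(K) is cyclic.* If K has several vertices, let e instead be an edge with distinct ends, and let Δ be empty. Starting from e, repeatedly adjoin any triangle that has at least two sides already present. Call the resulting subcomplex K₁. Its fundamental group is trivial or generated by e.

A regular neighborhood of K₁ ∪ Δ is therefore simply connected, and its boundary consists of normal spheres. By our assumption they meet K in vertex links. So K is obtained from a neighborhood of K₁ by adding cones, and π₁(K) ≅ ℤ.

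By the loop theorem, M now has a nonseparating compressing disc. Extend it over an outer collar of Σ and make it normal. It has nonzero intersection number with a loop in K, so one of its tracks is not a vertex link. This contradicts our assumption. ∎

*Proof of Theorem 1.2.* An oriented regular neighborhood of a complex in ℝ³ is determined by the embeddings of its vertex links in 2-spheres; compare [MSTW]. There are 2^{O(n log n)} choices. Each choice that is consistent along the edges gives a 3-manifold with one handle for each simplex, which we triangulate with O(n) tetrahedra. Discard those with a closed component. We must decide whether any of the others is embeddable.

The 2-skeleton of such a triangulation is a spine for the manifold with some balls removed, and removing balls does not affect embeddability. Form a directed graph on all gluings of its O(n) triangles, with an arrow from a spine K to K_x whenever x is simplifying. Theorem 2.2 computes the arrows. The number of vertices increases along each arrow, so all paths have length O(n).

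By Proposition 2.4, our spine is embeddable exactly when it leads to an embeddable spine whose boundary consists of spheres. Coning off those spheres gives a closed triangulation with O(n) tetrahedra. Recognition of S³ takes time 2^{O(n)} [JR, Bu] and is in NP [Sc]. Searching the graph gives the time bound. Guessing a path, together with Savitch's theorem, gives the space bound. ∎

*Proof of Theorem 1.4.* Let K be the 2-skeleton. We claim that the answer is yes exactly when K has a two-sided track of genus at most g with total weight one on μ. Theorem 2.2 then applies.

Given a spanning surface after surgery, arrange that it meets μ once and remove returning arcs. The track through its point on μ thickens to a subsurface, and so is as required.

Conversely, such a track has one boundary curve that crosses μ once. Its other curves on that torus are inessential. On each remaining torus its essential curves are parallel, and we fill along their slope, or along any slope if there are none. All boundary curves but the first can now be capped by disjoint discs. ∎

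### 2.5 Previous work on surfaces with unknown boundary

Earlier algorithms use an average length estimate to find one short boundary curve, attach a 2-handle along it, and repeat [JS, JRS, MSTW, dMT]. Each round feeds its bound into the next, which is a main source of their running times. We never bound the lengths of the curves in this way.

Tracks are due to Dunwoody [Du]. That cutting along them does not increase the number of triangles underlies Delzant's invariant [De]. Lemma 2.3 adapts the crushing of Jaco and Rubinstein [JR], in the stepwise form given by Burton [Bu].

Below we use the tree–cotree decomposition [Ep] and the interval pairings of [AHT]. The overall plan, to bound periodicity and then search a graph of short equations, comes from word equations [Pl]. Proposition 5.1 is in the spirit of Masur and Minsky's use of train tracks to prove quasiconvexity of the disc set [MM].

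## 3. Two trees and their common contour

Fix a two-sided track x of genus h, and put N = n + h. The edges of τ at each angle form a linearly ordered set of parallel arcs.

**3.1 Lemma.** *The graph τ has a spanning tree T that is a union of O(n) intervals of parallel arcs.*

*Proof.* Go through the edges angle by angle, in order within each angle. Accept an edge unless it closes a cycle with edges already accepted. Call a rejected edge *critical* if the next edge at its angle is accepted. It suffices to show that there are at most 6n critical edges.

Otherwise, some nonempty sum mod 2 of the cycles they close avoids the first and last arcs of all 3n angles. The latest edge e of this sum is critical. Take a cycle through e in the sum. Since the cycle is two-sided and avoids the extreme arcs, we can move it sideways by one step so that e goes to its successor. The resulting closed walk uses that successor once, and otherwise uses only earlier edges. So the successor was rejected, a contradiction. ∎

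Choose a spanning tree T\* of the dual graph of τ in P̂ that uses no edge of T. Exactly 2h edges are *left over*.

### 3.2 Nodes and bands

Call the edges of Σ *rails*, and the points of γ on them *nodes*. Positions between consecutive nodes, and at the ends of a rail, are *gaps*. A node corresponds to a sector between consecutive half-edges at a vertex of τ.

Each edge of τ thickens to a rectangle with nodes at its corners. Its two *sides* are arcs of γ, and its two *ends* cross the edge. Ends form one cycle around each vertex of τ, and sides form one cycle around each face.

These cycles fall into O(n) *families* of parallel cycles. For vertices, there is at most one family for each edge of K. For faces, every family borders a central region of Σ. In each family choose a *gate*, which is an interval of parallel ends or sides containing one from each cycle.

Divide the edges of τ into O(N) intervals of parallel arcs, called *blocks*, so that:

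- each block lies in T, lies in T\*, or is a single leftover edge;
- each gate is a union of ends or of sides of whole blocks.

A block gives four *bands*, two of sides and two of ends. Each is an isometry from an interval of nodes to another. The gaps bounding these intervals are the *marks*. There are O(N) marks.

Define two graphs on the nodes:

G₁ = (all ends) ∪ (sides of edges in T),

G₂ = (all sides) ∪ (ends of edges not in T).

Their intersection ρ is the contour of T. It is a single cycle through all the nodes.

Each G_i has a spanning tree T_i. For T₁, delete the gates of the vertex cycles and one band of sides of each block in T. For T₂, delete the gates of the face cycles, one band of ends of each block in T\*, and the ends of the leftover edges.

Every deleted edge, other than a leftover end, has a *detour* in T_i. For an edge of a gate, go around the rest of its cycle. For any other, go around its rectangle, replacing gate edges by their detours. The detours of the edges of one band or gate are parallel.

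In G₁ we also allow the *long bands* formed by all the ends between two rails at one side of a triangle of K. In G₂ we allow the long bands formed by all the sides at one angle of Σ, divided only at the boundaries of gates. We regard the cycle edges of T_i as grouped into long bands. Its other edges are *crossing edges*, grouped by blocks.

A *ribbon* of width λ is a sequence of bands that carries an interval of λ nodes along. It is a *spiral* of pitch p > 0 if it returns to the same rail and acts as a translation by ±p.

Say that a two-sided track x′ *can replace* x if it has the same genus and crushing, has the same edges of weight 0 and of weight 1, and has a handle curve if x does.

**3.3 Proposition.** *There is E = O(N⁴) with the following property. If no track of smaller total weight can replace x, then every spiral of pitch p in T₁ or T₂ has width at most Ep.*

We prove this in Section 4, and use it in the following form.

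**3.4 Corollary.** *For such an x, each strand of a ribbon of width λ in G_i visits at most 2 + 2Eℓ/λ nodes of any interval of ℓ nodes.*

*Proof.* This is trivial for λ = 1. Otherwise the ribbon avoids leftover ends, and detours turn it into a ribbon in T_i. Visits to two distinct nodes of one rail, with the same transverse direction, give a spiral. So these nodes are at least λ/E apart. ∎

## 4. Removing spirals

*Proof of Proposition 3.3.* Fix p, and let R be a sufficiently large constant multiple of N.

Let B_i be the graph with a vertex for each rail and an edge for each band of T_i. A path in B_i defines an isometry between rails, each extended to a copy of ℤ. The nodes from which the path lifts to T_i form an interval. Since T_i is a tree, two paths having lifts with the same endpoints are homotopic.

A *core loop* is a cyclically reduced loop in B_i that is not a proper power and acts by a nonzero translation. The size of the translation is its pitch. We fix one representative of each core loop up to rotation and reversal. If the loop contains a crossing band, we choose the representative to end with one.

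Suppose a lift of a core loop of pitch p is preceded by another lift. Take its nodes except the last, together with all branches of T_i that hang from them. This is a subtree D attached to the rest of T_i by two parallel edges. We call D a *piece* if its nodes are at distance at least 2p from all marks. A piece of pitch p is *deep* if this distance is at least Rp.

A piece can be moved sideways, giving translates D + j. It is attached to D − p and D + p.

*Step 1: most lifts give pieces.* Let g be a core loop of pitch at most p with ℓ lifts. We claim that all but O(NRp) of them give pieces at distance at least Rp from the marks. We may assume that ℓ ≥ 5p.

First, a node lies on at most four lifts, not counting their last nodes. Otherwise two lifts pass through it with the same transverse direction and with starting nodes at most ℓ/2 apart. They pass through it at different positions along g. The part d of g between these positions is a loop that translates by at most ℓ/2.

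Let g′ be the rotation of g that begins with d. It lifts from at least ℓ − p consecutive nodes. Hence dg′ and g′d both lift from some node, and they end at the same node. So d commutes with g′ in the free group π₁(B_i), and is a power of g′. This is impossible, since d is reduced, nonempty and shorter than g′.

The lifts of g join up into at most p paths. Let F consist of their endpoints and of all nodes within Rp of a mark, so that |F| = O(NRp). In the subtree spanned by F, at most 2|F| nodes lie in F or have degree at least three. A lift that avoids these nodes has no node of F in its hanging branches. This proves the claim.

*Step 2: the structure of pieces.* Distinct pieces of pitch p in T_i are disjoint. Indeed, for v ∈ D, the reduced path from v to its translate in D + p runs to the core, follows it for one period, and then runs out again. This path determines the core loop and its lift, and hence D.

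If the core loop has a crossing band, then D is a union of whole cycles. It corresponds to a subtree of T or T\* with two attaching edges, so ρ passes through its nodes in two arcs.

If the core loop has no crossing band, then i = 2, because ends alone produce no translation. In this case D consists of one period of a spiraling face, with whole faces attached along subtrees of T\*. Here ρ passes through its nodes in one arc. The family of the spiraling face has fewer than 2p members, since that face recurs at distance p on both sides.

Call these arcs of ρ the *turns* of D. Translation preserves the transverse direction, and hence the orientation of P. So ρ continues beyond each turn with its translates by ±p.

*Step 3: the two trees have almost the same turns.* The *coil* of a turn is the cyclic sequence of bands read along one period of ρ there, up to reversal. Under detours it becomes a conjugate of the core loop or its inverse. So a coil is not a proper power.

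The deep pieces of pitch p have only c = O(N) different coils, with a constant independent of R. To see this, note that an extreme lift of a coil contains an edge that is first or last in its band. The coil is recovered by following ρ from a node v of that edge, in one of the two directions, until it reaches v + p or v − p.

Let u be one of these coils. Fix a starting point on it, and let ℓ be the number of its lifts to ρ. Let n_i(u) count the turns with coil u in deep pieces of T_i of pitch p. We claim that

ℓ − O(NRp) ≤ n_i(u) ≤ ℓ for i = 1, 2. (4.1)

For the upper bound, these turns are disjoint, and each contains the start of a lift of u.

For the lower bound, assume that ℓ ≥ 2p. The lifts of u join up into p arcs of ρ. Under detours, u becomes conjugate to g^{±k} for some core loop g of pitch p/k. The images of the arcs run through at least ℓ − O(p) lifts of g. By Step 1, all but O(NRp) of these give pieces D at distance at least Rp from the marks.

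An arc whose image passes through D contains a node of D or of an adjacent translate. Indeed, a detour can be long only by going around a cycle, and every cycle that meets D lies in D, except for a spiraling face. The gate of a spiraling face is too narrow to occur, since ℓ ≥ 2p.

The arc therefore follows the translates of a turn of D for a full period. So u is the k-th power of the coil of that turn. Hence, if any such D exists, then k = 1 and D has a turn with coil u. This proves (4.1).

*Step 4: a balanced set.* Call a nonempty set of deep pieces of pitch p *balanced* if every coil occurs equally often among the turns of its T₁-pieces and of its T₂-pieces.

For each coil, match turns of T₁ with turns of T₂ as far as possible. By (4.1), only O(N²Rp) turns are unmatched in all. Each piece has one or two turns, so the matching links the pieces into open and closed chains.

A chain with no unmatched turn is balanced. A chain with more than 2c + 2 pieces passes twice from T₁ to T₂ through the same coil within 2c + 2 steps, and the part between these passages is balanced. So either there is a balanced set of at most 2c + 2 pieces, or there are only O(N³Rp) deep pieces of pitch p.

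A spiral of width λ and pitch p₀ reduces to a conjugate of a power of a core loop. That loop has some pitch p ≤ p₀ and at least λ − p lifts. If λ > Ep₀ for a suitable E = O(N⁴), Step 1 excludes the second alternative. It remains to use a balanced set of m ≤ 2c + 2 ≤ R/10 pieces to reduce x.

*Step 5: excision.* For each piece D in the set, choose p consecutive translates D + j with 0 ≤ j ≤ Rp/2. We can do this greedily so that the translates chosen in each tree are distinct. By Step 2 they are then disjoint.

Delete from G_i the nodes of the chosen translates in T_i. Every edge of G_i that leaves a piece D goes to D ± p, and the edges to D + p are the translates of the edges from D − p. Join the loose ends of each such pair. The result is a system with the same bands on shorter rails, and the modified T_i is still a spanning tree.

The two bands of ρ at a node determine which interval between consecutive marks contains that node. Since the set is balanced, each such interval loses the same number of nodes for i = 1 as for i = 2. Every band lies in G₁ or G₂, so all four intervals belonging to a block still have equal length. The new widths therefore define a pattern x′, whose two graphs are the modified G₁ and G₂.

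Thus x′ again has a spanning tree and a dual spanning tree, with the same leftover edges. The ribbon graph formed by the spanning tree and the leftover edges has changed only by the excision of untwisted strips from the tree. Capping its boundary gives the closed surface. So x′ is a two-sided track of genus h.

In G₂ we have removed some curves of γ that have parallel copies on both sides, and have undone some full twists in spirals of γ. Neither operation affects the crushing or the existence of a handle curve. Nodes near marks survive, so the edges of weight 0 and 1 are unchanged. Hence x′ can replace x and has smaller weight. ∎

## 5. Short descriptions of the matching equations

From now on x satisfies Corollary 3.4.

Assign real lengths, of either sign, to the intervals between consecutive marks. Let A_i be the space of assignments for which every block band in G_i joins intervals of equal length. Put A = A₁ ∩ A₂. A point of A gives block widths that satisfy the matching equations. The Euler characteristic χ(P), which counts the vertices of τ minus its edges, extends to a linear function χ on A.

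The long bands of sides, joined along the rails, form a weighted train track t carrying γ. The block bands of ρ likewise form a weighted train track t′ carrying ρ. We comb both so that their switches are trivalent. A point of A₂ gives real weights on t. A point of A₁ or A₂ gives real weights on t′, and is determined by them.

Among the branches that are not closed loops, one of greatest weight is large at both ends, and so can be split. A split replaces this branch by a diagonal of smaller weight and changes no other weight. If the diagonal has weight zero, the split is *central*: two cusps cancel and the adjacent branches merge.

For an integer L ≥ 1, split branches of greatest weight until all branches other than loops have weight at most L. Call the results t_L and t′_L. We remove the loops of t as they appear. Each such loop is a family of γ, and every family with more than L members has been removed from t_L.

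Splitting acts linearly on real weights. Let V_L ⊂ A be the subspace on which the diagonal of every central split made so far has weight zero. On V_L, put

χ_L = χ + (the sum of the weights of the removed loops).

Let W_L be the image of V_L under the linear map

a ↦ (weights on t_L, weights on t′_L, χ_L).

**5.1 Proposition.** *There is a fixed polynomial-time algorithm such that, for every L, some input of O(N log N) bits makes it output a basis of W_L.*

*Proof.* Let U be the set of nodes within L of a mark. Call a side or end *far* if neither of its endpoints is in U, and *near* otherwise. The near edges form O(N) maximal stretches within the block bands.

Let Z consist of U, the endpoints of the near edges, and one cross-section on a rail of each branch of t_L and t′_L. Then Z is a union of O(N) intervals with O(NL) nodes in all.

An *i-class* is a component of the graph formed by all the nodes and the far edges of G_i. Every class meets Z. A path of far edges is a strand of a ribbon of width L. So by Corollary 3.4, each class meets Z in O(NE) nodes.

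*Step 1: weighting the classes.* A real function ψ on the nodes is *i-admissible* if it is constant on i-classes and has equal sums on the two intervals joined by each near stretch in G_i. Write ψ(Y) for its sum over a set Y. Summing between consecutive marks gives a point of A_i.

We claim that every a ∈ V_L arises in this way, for both values of i. The point a gives real positions to the marks on each rail. It therefore extends each band to a map y ↦ ±y + b between real lines.

Consider a closed walk of gaps, each step of which runs beside a far edge of G_i. Replace it by its detour. This does not change the composite of the real maps:

- For rectangles and vertex cycles, this holds because a ∈ A.
- A face gate used by the walk has more than L members, so its family has become a loop. The equations of V_L say that the real map around that loop is the identity.

The square of the resulting loop in B_i lifts to a closed walk in T_i. So the loop is trivial, and its real map is the identity.

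No mark lies beside a far edge. We can therefore assign positions Φ to all the gaps so that Φ agrees with a at the marks and is respected by every step beside a far edge. The differences of Φ across the nodes give the required ψ.

*Step 2: sums over intervals of Z.* Let Y₁, …, Y_m be any O(N) subintervals of Z. We claim that the space of vectors (ψ(Y₁), …, ψ(Y_m)), for ψ constant on i-classes, can be described with O(N log N) bits.

The classes are generated by O(N) isometries between intervals. We first show that their restrictions to Z are too, using the reduction of [AHT]. List all the nodes in one row with the intervals of Z first, subdividing the isometries as needed. Eliminate the last node as follows.

1. Discard identities, and trim reflections so that their domains and ranges are disjoint.
2. If any isometries involve the last node, choose one whose interval there is longest.
3. Use it to move all the other intervals that contain the last node.
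4. Delete that node, and shorten the chosen isometry.

This preserves the equivalence relation on the other nodes and does not increase the number of isometries. Repeat until only Z remains.

Call a node of Z *special* if its class contains the first or last node of some Y_j, or of the domain or range of one of these isometries. There are polynomially many special nodes. The isometries carry maximal intervals of nonspecial nodes onto one another. Shrink each such interval to one node.

The result is a system of O(N) isometries on polynomially many nodes, which takes O(N log N) bits to record. Each original class meets all the intervals of its shrunken class once, or meets all of them twice. So the vectors counting the nodes of a class in the Y_j are unchanged up to a factor of 2. These vectors span the space in question.

We may also append O(1) further coordinates whose values on each class are integers of polynomial size. Choose O(N) classes whose extended vectors span, and record for each its shrunken class, its factor, and the extra values.

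*Step 3: the weights of the split tracks.* As a track is split, each cusp travels from its mark along a path of gaps, which we call a *slit*. Given a point of A_i, the real maps of the bands give the slit a position on every rail that it crosses.

The weight of a branch is the difference between the positions of the slits or marks that bound its cross-section. A central split joins two slits into a path from one mark to another. The weight of its diagonal is, up to sign, the discrepancy between the position of this path and that of the second mark.

Each slit crosses Z only O(NE) times. Indeed, the weights of the two branches behind a cusp never increase. At the last split involving the cusp, their sum exceeded L. So the whole slit has a ribbon of width more than L/2 on one side, and Corollary 3.4 applies.

The first return of gaps to Z, along γ or along ρ, is given by O(N) isometries of intervals. The itineraries of all the slits through these can be recorded with O(N log N) bits. Record the order of the O(N) endpoints of return intervals, slits and cross-sections, together with the pairing of the return intervals. Then record the number of slit crossings between consecutive endpoints. Since the return maps are monotone, this determines the itineraries.

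Now let ψ be admissible, and let Φ be its cumulative sum along the rails. For γ we take i = 2, and for ρ either value of i. The real map of each return agrees with Φ at some gap. If the return uses only far edges, any of its gaps will do. Otherwise it is a single step in a near stretch, and we use an end of that stretch.

Measure positions from the left ends of the intervals of Z. Each return then has the form

y ↦ ±y ± ψ(Y) ± ψ(Y′)

for two subintervals Y and Y′ of Z. Following the itineraries, we can compute in polynomial time all the branch weights, and the diagonals of all central splits, as linear combinations of O(N) sums ψ(Y_j).

*Step 4: the Euler characteristic.* Let e_i be the linear function on A_i that counts the nodes of T_i minus its edges. On A, the function e₁ counts the vertices of τ minus the edges of T. The function e₂ counts the edges of all face gates minus the edges of T\*. On V_L, a removed loop has the weight of its gate. Hence

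χ_L = e₁ + e₂ − (widths of leftover blocks) − (widths of face gates not yet removed).

The last two terms are sums over intervals of U.

In terms of an admissible ψ, each component of the far part of T_i contributes its constant value to e_i, since it is a tree. Each near edge of T_i contributes minus the value at its initial node. Every such component meets Z. So the coefficient of any class in e_i is an integer of size O(NE), and Step 2 lets us append e_i as a coordinate.

*Step 5: assembly.* Take ψ₁ and ψ₂ constant on 1-classes and 2-classes respectively. Impose the following O(N) linear equations:

- each ψ_i is admissible;
- ψ₁ and ψ₂ give the same weights on t′_L;
- both give zero diagonals for the central splits of t′;
- ψ₂ gives zero diagonals for the central splits of t.

Undoing the splits shows that ψ₁ and ψ₂ give the same weights on t′. They therefore define the same point, which lies in A₁ ∩ A₂ and hence in V_L. By Step 1, every point of V_L occurs.

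Steps 2–4 describe these equations, the spaces over which their variables range, and the map to W_L, all with O(N log N) bits. Linear algebra now produces a basis. ∎

**5.2 Remark.** The two trees must be treated separately. In G₁ ∪ G₂, two translations can commute without being powers of one loop, and Step 1 of Section 4 fails. The genus bound is what lets two trees account for all but O(N) edges of τ.

## 6. Solving the Track Problem

*Proof of Theorem 2.2.* A *frame* specifies the following data, with no widths:

- a list of blocks at each angle, O(N) in all;
- which blocks lie in T, and which 2h of the others are left over;
- a set of *unit* blocks that includes the leftover ones;
- the gates;
- the order of the marks on each rail, including coincidences.

A frame takes O(N log N) bits and determines A, χ, t and t′. We allow only frames in which the rails over E₀ meet no block, and those over E₁ meet one unit block on each side.

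A *state* consists of a frame, two train tracks with O(N) branches and labeled cusps, a code of O(N log N) bits, and a record. The algorithm of Proposition 5.1 decodes the code to a subspace W of triples (weights, weights, scalar). The record lists:

- the pairs of cusps of t that have canceled;
- the branches that contain an original branch never yet split;
- for each branch of t′, the sequence of branches of unit blocks merged into it, with their directions.

There are 2^{O(N log N)} states. An *initial* state has the unsplit tracks of its frame, with any loops of t removed. Its subspace is the image of A under the map of Section 5.

A *transition* performs O(N) splits, each left, right or central. It removes the new loops of t and updates the record. It must obey three rules.

1. No branch of t′ containing a branch of a unit block is split.
2. Every removed loop contains an original branch that has never been split.
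3. For every (w, w′, z) in the new subspace, there are weights k_j for the newly removed loops such that undoing the splits, and replacing z by z − Σk_j, gives a vector in the old subspace.

A state is *accepting* if the following hold.

- The track t is empty, t′ is a single loop, and W contains the vector with weight 1 and scalar 2 − 2h.
- The ends of the leftover blocks, read around t′, spell a gluing word for an orientable surface of genus h.
- The strips determined by the frame and the canceled cusps give the gluing K′.
- If a handle curve is required, these strips join the regions on the two sides of some side of a unit block.

*Every solution gives an accepting path.* Choose a solution x of least weight, so that Proposition 3.3 applies. Use its frame, declaring the blocks of width one to be units. Let L decrease from the total weight of x to 1, and take the states (t_L, t′_L, W_L). These have codes by Proposition 5.1.

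Passing from L to L − 1 splits only branches of weight L, so it takes O(N) splits. Rule 1 holds because branches of weight one are never split. Rule 2 holds because no cusp lies inside a family, so its gate is never split. Rule 3 holds because V_{L−1} ⊂ V_L. At L = 1 no switches remain, and the state is accepting.

*Every accepting path gives a solution.* Start with the accepting vector and apply rule 3 backwards. Undoing a split only adds weights, so we obtain positive integer weights on the original t′. The vector now lies in the image of A, so these weights are the block widths of a pattern x. By rule 1, the unit blocks have width one.

By rule 2, the weight of each removed loop equals an original weight of t, and so is a positive integer. Hence all the intermediate weights of t are positive, and the path describes an actual splitting of γ. The loop weights add up to the number of curves of γ. It follows that χ(P̂) = 2 − 2h, and that the record gives the crushing and the handle curve correctly.

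The curve ρ is connected and visits every node, so τ is connected. A collar of ρ together with the leftover edges is an orientable subsurface of genus h. Since χ(P̂) = 2 − 2h, the surface P̂ is orientable of genus h. Thus x is a solution.

Each transition is checked by linear algebra in polynomial time. Searching the graph of states takes time 2^{O(N log N)}. Savitch's theorem gives polynomial space. ∎

## 7. Future work

Accepting paths may be exponentially long, so our argument does not place these problems in NP. It also says nothing about the conjecture of Dunfield and Hirani that knot genus is in P when b₂(Y) = 0.

The factor log n in Theorem 1.2 has several sources, including the choice of thickening, the crushings, and the states of the automaton. For a link exterior the first of these disappears. Can link exteriors be recognized in time 2^{O(n)}?

Finally, Theorem 2.2 holds in every genus, while Proposition 2.4 uses only spheres. A version of that proposition for Heegaard surfaces would give an approach to computing the least Heegaard genus of a closed 3-manifold containing a given complex. This is the analogue, one dimension up, of the genus of a graph.
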